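\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}

\begin{document}

\title[Propagation of smallness through singularities]{Quantitative propagation of smallness through Navier-Stokes singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a three-balls inequality for the vorticity of an arbitrary suitable weak solution of the 3D Navier-Stokes equations. It holds at every time, including singular times, and its constant is a double exponential of the local energy. No symmetry, critical bound, blow-up rate or behavior at spatial infinity is assumed.

Consequently, a singularity forces an explicit amount of vorticity into every nearby ball at the blow-up time. On the torus we obtain a priori lower bounds for suitable Leray-Hopf solutions in every ball, before, at and beyond any blow-up time. These include an a priori bound for the exponential rate of decay. We also obtain blow-up from the right under a hypothesis made only at the singular point and only along a sequence of scales.
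\end{abstract}

\maketitle

\section{Introduction}
We ask how much of a singularity of the Navier-Stokes equations
\begin{equation}\label{NSE}
\partial_t v-\Delta v+v\cdot\nabla v+\nabla\pi=0,\qquad \operatorname{div}v=0
\end{equation}
must be visible at a single moment, at or after the blow-up time. With a smooth force, singularities have now been constructed \cite{OpenAI,LR26}. According to \cite{LR26}, Alp\"oge and Buckmaster have also announced an unforced Type I singularity.

Leray \cite{Le} described the growth of subcritical norms before a first blow-up time $T^*$. The first information about $v(\cdot,T^*)$ itself came from Escauriaza, Seregin and \v{S}ver\'ak \cite{ESS}. Their backward uniqueness theorem shows that on $\R^3$ this profile cannot vanish. Tao \cite{Ta21} made their method quantitative, and Barker and Prange \cite{BP21} derived a triple exponentially small lower bound for the profile. For approximately axisymmetric data, Barker \cite{B25} improved this to a single exponential at $T^*$ and proved a double exponential bound at later times. He also showed that logarithmic perturbations of the bound $|v|\le M/|x|$ force blow-up from the right of $T^*$.

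All of these arguments need a half-space, or an annulus of large ratio, on which the solution is regular. Such a region is supplied by spatial infinity or by a critical bound, and the lower bounds of \cite{BP21,B25} are located in it. Numerical computations take place in compact domains and resolve the near field best, as is stressed in \cite{B25}. In that setting no such region is available a priori. The aim of this paper is to remove the need for it.

\subsection{Main results}
We write $\omega=\nabla\times v$. Below, $M_0$ and $C_0$--$C_2$ are universal constants.

\begin{theorem}\label{thm:local}
Let $M\ge M_0$ and let $(v,\pi)$ be a suitable weak solution in $B(2)\times(-M^{-1},0)$ with
\begin{equation}\label{energy}
\sup_{t}\int_{B(2)}|v|^2dx+\int_{-1/M}^0\int_{B(2)}\big(|\nabla v|^2+|\pi|^{\frac32}\big)\,dxdt\le M.
\end{equation}
Suppose that for some ball $B'\subset B(\frac1{16})$ of radius $M^{-1}$ and some $\varepsilon>0$,
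\begin{equation}\label{small}
\|\omega(\cdot,0)\|_{H^{-1}(B')}\le\varepsilon\le\exp(-\exp(M^{C_0})).
\end{equation}
Then $v$ has no singular point in $B(\frac18)\times[-e^{-M^{C_0}},0]$, and $|\omega|+|\nabla\omega|\le1$ there. Moreover,
$$\|\omega(\cdot,0)\|_{L^2(B(1/8))}\le\varepsilon^{1/M}.$$
\end{theorem}

In particular, every solution satisfying \eqref{energy} obeys the three-balls inequality
$$\|\omega(\cdot,0)\|_{H^{-1}(B(1/8))}\le \exp(\exp(M^{C_0}))\,\|\omega(\cdot,0)\|_{H^{-1}(B')}^{1/M}.$$

Our second result concerns $\T^3=\R^3/\mathbf{Z}^3$, where there is no far field.

\begin{theorem}\label{thm:torus}
Let $M\ge M_0$ and let $v$ be a suitable Leray-Hopf solution on $\T^3\times(0,\infty)$. Suppose that its initial data has mean zero, with $\|\nabla v_0\|_{L^2}\le M$ and $\|v_0\|_{L^2}\ge M^{-1}$. Then
\begin{equation}\label{toruslower}
\|v(\cdot,t)\|_{L^2(\T^3)}\ge\exp\big(-e^{M^{C_1}}(1+t)\big)\qquad\text{for all } t\ge0 .
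\end{equation}
For $t\ge M^{-5}$, the same lower bound holds for $\|\omega(\cdot,t)\|_{H^{-1}(B)}$, where $B$ is any ball of radius $M^{-1}$.
\end{theorem}

If $v$ is singular somewhere, then $\|v_0\|_{L^2}\|\nabla v_0\|_{L^2}\gtrsim1$. So for singular solutions only the $H^1$ bound on the data is needed, and the conclusion makes no reference to a blow-up time.

Finally we turn to blow-up from the right. Put
$$M(r):=M_0+\frac1r\sup_{-4r^2<t<0}\int_{B(2r)}|v|^2dx+\frac1r\int_{Q(2r)}|\nabla v|^2dxdt+\frac1{r^2}\int_{Q(2r)}|\pi|^{\frac32}dxdt.$$

\begin{theorem}\label{thm:right}
Let $(v,\pi)$ be a suitable weak solution in $B(1)\times(-1,1)$ with a singular point at $(0,0)$. Then
\begin{equation}\label{trace}
\frac1r\int_{B(r)}|v(x,0)|^2dx\ge\exp(-\exp(M(r)^{C_2}))\qquad\text{for all }0<r<\tfrac12 .
\end{equation}
Suppose in addition that $M(r)^{C_2}\le\frac12\log\log\frac1r$ along some sequence $r\to0$. Then for all $q\in(3,\infty]$ and $\rho\in(0,1)$,
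$$\lim_{t\downarrow0}\|v(\cdot,t)\|_{L^q(B(\rho))}=\infty .$$
If $\liminf_{r\to0}M(r)<\infty$, this also holds for $q=3$.
\end{theorem}

The hypothesis involves no spatial decay. By \cite{AB19} it holds if $\sqrt{-t}\,\|v(\cdot,t)\|_{L^\infty}$ is bounded, a case left open in \cite{B25}.

\subsection{Comparison with previous literature and strategy}
Three-balls inequalities for parabolic equations with bounded coefficients were proved in \cite{EFV}. Backward uniqueness for bounded mild solutions of \eqref{NSE} on $\R^3$ is treated in \cite{LYY}. For strong periodic solutions, a bound like \eqref{toruslower} follows from log-convexity \cite{BT}, but its constant depends on $\int\|v\|_{L^\infty}^2dt$. We know of no published result of this kind that applies through a singular time without either spatial infinity or a critical bound.

\subsubsection{An expanding ball of small vorticity}
Partial regularity gives a small ball that is regular up to time $0$. If $\omega(\cdot,0)$ is tiny there, then $\omega$ is tiny there at slightly earlier times as well. We follow the largest concentric ball on which the vorticity is small. If its radius is $L$ at time $-\tau$, then at depth $s$ inside it the vorticity is at most about $e^{-\lambda s}$, where $\lambda\sim L/\tau$. This is a local form of the half-space estimate of \cite{ESS}.

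At a time when the enstrophy is $E$, the solution is smooth at the scale $1/E$. If $E\ll\lambda$, the decay is too fast to stop at the boundary of the ball, and the ball must expand. Heuristically, then, halting the expansion costs an amount of dissipation comparable to $L$ in \emph{each} dyadic interval of time. The total dissipation is finite, so the ball eventually covers $B(\frac18)$. This count of dyadic intervals produces the inner exponential in \eqref{small}. Pigeonholing of the dissipation is used in a related way in \cite{LR24}.

\subsubsection{Avoiding losses between scales}
The decay rate $\lambda$ must be carried from the scale $L$ down to the scale $1/E$. A loss of a constant factor at each dyadic scale would destroy the argument. We avoid it with two tools.

First, we show that vorticity enters the ball more slowly than the total speed bound of \cite{FGT,Ta13} would allow (Proposition \ref{pro:persist}). This is a form of local-in-space smoothing \cite{JS,KMT} relative to a potential flow.

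Second, we use one Carleman weight for all scales. Its convexity at each scale is fitted to the velocity and to the motion of the boundary of the ball. Weights fitted to the coefficients were used by Koch and Tataru \cite{KT}.

\subsection{Remarks}
\subsubsection{What remains open}
We do not prove that every singularity blows up from the right. For a general singular point, \eqref{trace} gives only the lower bound $\exp(-\exp(r^{-C}))$ for small $r$.

\subsubsection{Optimality}
Shear flows of frequency $M$ show that the decay rate in \eqref{toruslower} is at least polynomial in $M$. We do not know whether $e^{M^{C_1}}$ can be replaced by a power of $M$. Where the far-field bound of \cite[Theorem 1]{B25} applies, it is smaller by only one exponential, against our two.

\subsubsection{Bounded domains}
Theorem \ref{thm:local} applies at interior points of any domain. This includes the axis of the periodic cylinder that motivates \cite{B25}.

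\subsection{Notation}
We write $X\lesssim Y$ if $X\le CY$ with $C$ universal. We set $Q((x,t),r)=B(x,r)\times(t-r^2,t)$ and $Q(r)=Q((0,0),r)$. Suitable weak solutions are as in \cite{CKN,ESS}, and we always take the representative that is weakly continuous in time. A point is \emph{regular} if $v$ is bounded in some such cylinder with top at that point, and \emph{singular} otherwise. We put $\mathcal{R}(F)=(-\Delta)^{-1}\partial_i\partial_jF_{ij}$.

We use $\varepsilon$-regularity in the form of \cite[Lemma 2.2]{ESS}. If
\begin{equation}\label{CKN}
r^{-2}\int_{Q(z,r)}\big(|v|^3+|\pi-c(t)|^{\frac32}\big)\,dxdt
\end{equation}
is below a universal constant for some function $c(t)$, then each $\nabla^jv$ is continuous on the closure of $Q(z,r/2)$, and $|\nabla^jv|\lesssim_j r^{-j-1}$ there. By the vorticity equation, $\partial_t\omega$ is then continuous as well.

\section{Quantitative epochs and regions of regularity}
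In Sections 2--4 the assumptions of Theorem \ref{thm:local} are in force. Let $a$ be a large universal constant, fixed in Section 4, and set
$$N=\lceil M^{a+15}\rceil,\qquad n=\lceil M^{2a+15}\rceil,\qquad \tau_k=2^{-20k},\qquad C_0=2a+16 .$$
The constant $M_0$ is chosen last. Thus each fixed power of $M$ or $n$ is less than $2^{N/100}$, and $\log(1/\varepsilon)\ge\tau_n^{-3}$. Define
$$g(t)=1+\|v(\cdot,t)\|_{H^1(B(2))}^2+\|v(\cdot,t)\|_{L^3(B(2))}^3+\|\pi(\cdot,t)\|_{L^{3/2}(B(2))}^{3/2},$$
extended by zero outside $(-M^{-1},0)$. Then $\int g\,dt\le M^2$.

\begin{lemma}\label{lem:basic}
We have
\begin{equation}\label{L6}
\|v(\cdot,t)\|_{L^6(B(2))}^2+\|\pi(\cdot,t)\|_{L^3(B(3/2))}\lesssim g(t).
\end{equation}
Let $x\in B(1)$ and $\rho\le\frac18$, and suppose that the local energy inequality holds starting from $t_1$. With $\nu=\int_{t_1}^{t_2}g\,dt$,
\begin{equation}\label{locen}
\sup_{t_1\le t\le t_2}\int_{B(x,\rho)}|v|^2\lesssim\rho^2\|v(\cdot,t_1)\|_{H^1(B(2))}^2+\nu+\nu^2/\rho .
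\end{equation}
For $\rho\le\frac1{16}$, the function $\pi^\rho=\pi-\mathcal R(1_{B(x,\rho)}v\otimes v)$ satisfies
\begin{equation}\label{far}
\|\nabla\pi^\rho\|_{L^\infty(B(x,\rho/2))}\lesssim\sum_{\rho'=2^i\rho\le1/8,\ i\ge1}(\rho')^{-4}\int_{B(x,\rho')}|v|^2+g^{2/3}.
\end{equation}
\end{lemma}

\begin{proof}
On any ball $B\subset B(2)$, the function $\pi-\mathcal R(1_Bv\otimes v)$ is harmonic and has $L^{3/2}(B)$ norm $\lesssim g^{2/3}$. Together with the Calder\'on-Zygmund estimate and the decay of the kernel of $\mathcal R$, this gives \eqref{L6} and \eqref{far}.

For \eqref{locen}, use the local energy inequality with $\phi^2$, where $\phi$ is a cut-off between $B(x,\rho)$ and $B(x,2\rho)$. Let $A=\sup_t\|\phi v\|_{L^2}^2$. The flux terms are bounded by
$$C\rho^{-1}\int g\,\|\phi v\|_{L^{3/2}}dt\lesssim\nu\rho^{-1/2}A^{1/2}.$$
The remaining terms are estimated by H\"older's inequality and \eqref{L6}.
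\end{proof}

Let $M\le E\le2^{30n}$ and $\Theta\ge E^{-2}$. We call a time $t_1\in[-2\tau_N,0)$ \emph{$(E,\Theta)$-good} if
$$\int_{t_1-\theta}^{t_1+\theta}g\,dt\le E\theta\qquad\text{for all }0<\theta\le\Theta .$$
Weak continuity then gives $\|v(\cdot,t_1)\|_{H^1(B(2))}^2\le E$.

\begin{lemma}[Epochs of regularity]\label{lem:epoch}
There is a universal $c_0>0$ with the following property. If $t_1$ is $(E,\Theta)$-good, then $|\nabla^jv|\lesssim_jE^{j+1}$ for $x\in B(1)$, $|t-t_1|\le c_0E^{-2}$ and $t\le0$.
\end{lemma}

\begin{proof}
Let $r=e_0/(3E)$ with $e_0$ small, and let $|t-t_1|\le r^2$. Then $\int_{t-2r^2}^tg\le e_0r$. Apply \eqref{locen} from a time in $[t-2r^2,t-r^2]$ at which $g\le e_0/r$. This gives $\int_{B(x,\rho)}|v|^2\lesssim e_0\rho^2/r$ on $[t-r^2,t]$ for $r\le\rho\le\frac18$.

Interpolation with \eqref{L6} yields $\int_{t-r^2}^t\int_{B(x,2r)}|v|^3\lesssim e_0^{3/2}r^2$. By \eqref{far}, $|\nabla\pi^{2r}|\lesssim e_0r^{-3}+g^{2/3}$ on $B(x,r)$. Hence \eqref{CKN} is $\lesssim e_0$ on $Q((x,t),r)$.
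\end{proof}

The next result allows the scaled dissipation $m$ to be large. It matters that the required radius $m^{9/10}$ is sublinear in $m$.

\begin{proposition}\label{pro:smoothing}
There is a universal $m_0$ with the following property. Let $t_1$ be $(E,\Theta)$-good and $0<\theta\le\min(\Theta,|t_1|)$. Put $m=\max(m_0,E\sqrt\theta)$ and $d=m^{0.9}$, and assume $d\sqrt\theta\le\frac1{100}$. Suppose that $x_0\in B(\frac34)$ and
$$|\omega(\cdot,t_1)|\le e^{-100n}\quad\text{on }B(x_0,2d\sqrt\theta).$$
Then $(x_0,t_1+\theta)$ is regular, and at this point
$$|\nabla v|\lesssim\theta^{-1},\qquad|\nabla^jv|\lesssim_j(m^{0.06}\theta^{-1/2})^{j+1}.$$
\end{proposition}

\begin{proof}
Translate and rescale so that $x_0=0$ and the time interval is $[0,1]$. Then $\|v(\cdot,0)\|_{L^6}^2\lesssim m$, and the time integrals of $\|\nabla v\|_{L^2}^2$, $\|v\|_{L^6}^2$ and $\|\pi\|_{L^3}$ are $\lesssim m$.

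\textbf{Step 1: subtracting a potential flow.}
Let $h$ be the gradient part of the Helmholtz decomposition of $v(\cdot,0)$ on $B(2d)$, and put $u=v-h$. The field $h$ is harmonic, and $\|h\|_{L^2(B(2d))}\lesssim d\sqrt m$. Hence
$$|\nabla^jh|\lesssim_jUd^{-j}\quad\text{on }B(d),\qquad U:=m^{0.05}.$$
The div-curl estimate gives $\|u(\cdot,0)\|_{L^2(B(2d))}\lesssim d^{5/2}e^{-100n}\lesssim m^{-1}$.

The field $h$ is a smooth steady solution with pressure $-|h|^2/2$. So, with $\Pi=\pi+|h|^2/2$, for cut-offs $\phi(x)\ge0$ we have
\begin{equation}\label{LEI}
\begin{split}
\int\phi|u(t)|^2+2\int_0^t\!\!\int\phi|\nabla u|^2\le{}&\int\phi|u(0)|^2+\int_0^t\!\!\int|u|^2(\Delta\phi+v\cdot\nabla\phi)\\
&+2\int_0^t\!\!\int\big(\Pi\,u\cdot\nabla\phi-\phi\,u\otimes u:\nabla h\big).
\end{split}
\end{equation}
Define
$$Y(\rho)=\sup_{0\le t\le1}\int_{B(\rho)}|u|^2+\int_0^1\int_{B(\rho)}|\nabla u|^2 .$$
We repeat the proof of \eqref{locen} for \eqref{LEI}, using $\|h\|_{L^6(B(d))}^2\lesssim m$. The last term is absorbed because $U/d$ is small. We obtain
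\begin{equation}\label{Ytop}
Y(d/2)\lesssim m+m^2/d\lesssim m^{-0.7}d^2 .
\end{equation}

\textbf{Step 2: descent in the radius.}
We claim that
\begin{equation}\label{Yclaim}
Y(\rho)\le m^{-0.6}\rho^2\qquad\text{for }\rho=2^{-i}d\ge m^{0.06},\ i\ge1 .
\end{equation}
For $i\le4$ this follows from \eqref{Ytop}. Let $i\ge5$, and assume \eqref{Yclaim} for the larger radii.

Put $F=v\otimes v-h\otimes h$ and $\Pi'=\Pi-\mathcal R(1_{B(2\rho)}F)$. Then
$$\Pi'=\mathcal R(1_{B(d/2)\setminus B(2\rho)}F)+\Big(\tfrac12|h|^2+\mathcal R(1_{B(d/2)}h\otimes h)\Big)+\pi^{d/2}.$$
We bound the gradient of each term on $B(3\rho/2)$.
\begin{itemize}
\item For the first term we use the induction hypothesis and $|F|\lesssim|u|^2+U|u|$.
\item The second term is harmonic in $B(d/2)$, and its gradient is $\lesssim U^2/d=m/d^2$.
\item For the third, \eqref{locen} gives $\int_{B(\rho')}|v|^2\lesssim m(\rho')^2$ for $\rho'\ge d$, so the sum in \eqref{far} is $\lesssim m/d^2$. After rescaling, the term $g^{2/3}$ in \eqref{far} has $L^{3/2}_t$ norm at most $\theta^{7/6}m^{2/3}\le m/d^2$.
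\end{itemize}
Therefore
\begin{equation}\label{Piprime}
\|\nabla\Pi'\|_{L^{3/2}_tL^\infty_x(B(3\rho/2))}\lesssim m^{-0.6}\rho^{-2}+Um^{-0.3}\rho^{-3/2}+m^{-0.8}.
\end{equation}

Now use \eqref{LEI} with a cut-off between $B(\rho)$ and $B(3\rho/2)$. We have $\int_0^1\int_{B(2\rho)}|u|^3\lesssim Y(2\rho)^{3/2}$. Estimate the quadratic part of $\mathcal R(1_{B(2\rho)}F)$ in $L^{3/2}$ and its linear part in $L^2$. This gives
$$Y(\rho)\lesssim m^{-2}+\frac U\rho Y(2\rho)+\frac{Y(2\rho)^{3/2}}\rho+\rho^{3/2}Y(2\rho)^{1/2}\|\nabla\Pi'\|_{L^1_tL^\infty_x}.$$
It follows that
$$\frac{Y(\rho)}{m^{-0.6}\rho^2}\lesssim m^{-0.3}+\frac U\rho+m^{-0.5}\rho^{1/2}\lesssim m^{-0.01}.$$
For large $m_0$ this proves \eqref{Yclaim}.

\textbf{Step 3: regularity.}
Take the smallest $\rho$ in \eqref{Yclaim}, so that $Y(2\rho)\lesssim m^{-0.48}$. Let $r=m^{-0.06}$, and write $\pi=\mathcal R(1_{B(2\rho)}F)+\Pi'-|h|^2/2$. By \eqref{Piprime}, the quantity \eqref{CKN} on $Q((0,1),r)$ is at most a constant times
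$$(rU)^3+r^{-2}\big(Y(2\rho)^{3/2}+U^{3/2}\rho^{3/4}Y(2\rho)^{3/4}\big)+r^{5/2}\lesssim m^{-0.03}.$$
Hence $|\nabla^jv|\lesssim_jr^{-j-1}$ on $Q((0,1),r/2)$.

The function $ru(r\,\cdot,1)$ is bounded in $C^6(B(\frac12))$ and has $L^2$ norm $\lesssim m^{-0.21}$. By interpolation its gradient is $\lesssim m^{-0.14}$. Thus $|\nabla v(0,1)|\lesssim r^{-2}m^{-0.14}+U/d\lesssim1$.
\end{proof}

We call a space-time set \emph{clear} if all its points are regular and $|\omega|+|\nabla\omega|\le1$ on it. Fix a radial mollifier $\zeta$ supported in $B(\frac12)$, and write $\zeta_s=s^{-3}\zeta(\cdot/s)$. Since $\Delta v=-\nabla\times\omega$, if $B(x,s/2)\times\{t\}$ is clear then
\begin{equation}\label{mean}
|v-\zeta_s*v|+s|\nabla v-\nabla\zeta_s*v|\lesssim s^2\qquad\text{at }(x,t).
\end{equation}

\begin{proposition}[Persistence of small vorticity]\label{pro:persist}
There are universal constants $K\ge100$ and $K'\ge1$ with the following property. Put
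$$\eta=e^{-Kn},\qquad\beta_E(\theta)=K'\big(E^{9/10}\theta^{19/20}+\sqrt{n\theta}\big).$$
Let $t_1$ be $(E,\Theta)$-good and $0\le\theta\le\min(\Theta,|t_1|)$, with $\beta:=\beta_E(\theta)\le\frac1{100}$. Suppose that $|\omega(\cdot,t_1)|\le\eta$ on a ball $B(y,R)\subset B(\frac34)$, where $R-\beta\ge2^{-n}$. Then $B(y,R-\beta)\times[t_1,t_1+\theta]$ is clear.
\end{proposition}

\begin{proof}
Let $x_0\in B(y,R-\beta)$. On $B(x_0,\beta/2)$, use Lemma \ref{lem:epoch} for $t-t_1\le c_0E^{-2}$ and Proposition \ref{pro:smoothing} for later $t$. The solution is regular there, with $|\nabla^jv|\lesssim_jE^{j+1}$. Let $V_j(t)$ be the integral over $[t_1,t]$ of $\sup_{B(x_0,\beta/2)}|\nabla^jv|$. For large $K'$,
$$V_0\le\beta/16,\qquad V_1\le C\log(2+E^2)\le Cn,$$
where $C$ does not depend on $K$ or $K'$.

We have $(\partial_t-\Delta+v\cdot\nabla)|\omega|\le|\nabla v||\omega|$. For $\theta>0$ and $\xi=\beta/(16\theta)$, the maximum principle on $B(x_0,\beta/2)$ gives
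$$|\omega|\le e^{V_1}\Big(\eta+CE^2\sum_{i,\pm}\exp\big(\pm\xi(x-x_0)_i-\tfrac14\xi\beta+\xi V_0+\xi^2(t-t_1)\big)\Big).$$
At $x_0$, each exponent in the sum is at most $-\beta^2/(128\theta)\le-(K')^2n/128$. So if $K'$ is large in terms of $K$, then $|\omega|\le2e^{Cn}\eta$ on $B(y,R-\beta)$. For large $K$, interpolation with $|\nabla^2\omega|\lesssim E^4$ finishes the proof.
\end{proof}

\section{Carleman inequalities and decay inside a clear ball}
Put $L_0=M^{-5}$. The ball $B'$ contains $\gtrsim M^{12}$ disjoint balls of radius $4L_0$, and $\iint(|v|^3+|\pi|^{3/2})\lesssim M^{3/2}$. So for the center $y$ of one of these balls, \eqref{CKN} is $\lesssim M^{-1/2}$ on $Q((y,0),4L_0)$. This point $y$ is fixed from now on. We have
\begin{equation}\label{seed}
|\nabla^jv|\lesssim_jL_0^{-j-1}\ \text{ on }Q((y,0),2L_0),\qquad\|\omega(\cdot,0)\|_{L^2(B(y,L_0))}\le\varepsilon^{1/3}.
\end{equation}
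The second bound follows from the first and \eqref{small} by interpolation.

We use Tao's unique continuation inequality \cite[Proposition 4.3]{Ta21}, in the form quoted in \cite[Section 4]{B25}.

\begin{proposition}\label{pro:tao}
Let $w,\partial_tw,\nabla w,\nabla^2w$ be continuous on $\{|x|\le d\}\times[-T_1,0]$, where $d^2\ge16000T_1$. Suppose that $|(\partial_t-\Delta)w|\le T_1^{-1}|w|+T_1^{-1/2}|\nabla w|$ there, and put $e(w)=T_1^{-1}|w|^2+|\nabla w|^2$. Then for $0<\underline s\le\bar s<T_1/30000$,
\begin{multline*}
\int_{-2\bar s}^{-\bar s}\int_{|x|\le d/2}e(w)e^{\frac{|x|^2}{4t}}\,dxdt\lesssim e^{-\frac{d^2}{500\bar s}}\int_{-T_1}^0\int_{|x|\le d}e(w)\,dxdt\\
+\Big(\frac{\bar s}{\underline s}\Big)^{\frac32}\Big(\frac{3e\bar s}{\underline s}\Big)^{\frac{d^2}{200\bar s}}\int_{|x|\le d}|w(x,0)|^2e^{-\frac{|x|^2}{4\underline s}}dx .
\end{multline*}
\end{proposition}

\begin{lemma}\label{lem:gauss}
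Fix a universal $\alpha'\in(0,\frac1{10})$. Let $L_0/4\le R\le\frac12$ and $\tau_n\le T_1\le\tau_{N-1}$. Suppose that $v$ is regular on $B(y,R)\times[-T_1,0]$, with $|v|+|\nabla v|+|\nabla\omega|\le M^{20}$ there. Then
\begin{equation}\label{finalsmall}
\|\omega(\cdot,0)\|_{L^2(B(y,(1-\alpha')R))}\le\varepsilon^{1/M}.
\end{equation}
Moreover, for $\alpha'R\le d\le R/2$ and $\tau_n^2\le\bar s<T_1/30000$,
\begin{equation}\label{gauss}
\int_{-2\bar s}^{-\bar s}\int_{B(y,R-2d)}\big(|\omega|^2+|\nabla\omega|^2\big)\le e^{-cd^2/\bar s},
\end{equation}
where $c>0$ does not depend on $\alpha'$.
\end{lemma}

\begin{proof}
Let $B(x,d)\subset B(y,R)$ with $d\ge M^{-6}$, and let $\gamma\ge100$. Put $b=\|\omega(\cdot,0)\|_{L^2(B(x,d/\gamma))}$. For $0<\bar s<T_1/30000$, we claim that
\begin{equation}\label{onestep}
\int_{-2\bar s}^{-\bar s}\int_{B(x,\frac d{30})}\big(|\omega|^2+|\nabla\omega|^2\big)+\int_{B(x,\frac d{60})}|\omega(\cdot,0)|^2\le e^{-cd^2/\bar s}+e^{C(\log\gamma)d^2/\bar s}b^2 .
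\end{equation}
Powers of $M$ and $1/\bar s$ are absorbed by these exponentials, because $\bar s\le2^{-N}$.

For the first integral, apply Proposition \ref{pro:tao} with $\underline s=\gamma^{-3}\bar s$. On $B(x,d/30)$, the weight on the left is at least $e^{-d^2/(3600\bar s)}$. Outside $B(x,d/\gamma)$, the Gaussian on the right is at most $e^{-\gamma d^2/(4\bar s)}$, which dominates the factor in front of it.

For the second integral, start from a time in $[-2\bar s,-\bar s]$ at which $\int_{B(x,d/30)}|\omega|^2$ is at most its average. Make a forward $L^2$ estimate for $\omega$, with a cut-off and the weight $\exp(-2\xi(|\cdot-x|-d/60)_+)$, where $\xi=c'd/\bar s$. The growth factor is $e^{C\xi^2\bar s}$, and the cut-off error carries the factor $e^{-\xi d/100}$. For small $c'$ this gives \eqref{onestep}, after decreasing $c$.

Suppose that $b\le\bar b\le\varepsilon^{1/M}$. Choose $\bar s$ so that the two terms on the right of \eqref{onestep} are equal when $b=\bar b$. This choice is admissible because $\log(1/\varepsilon)\ge\tau_n^{-3}$. We obtain
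$$\|\omega(\cdot,0)\|_{L^2(B(x,d/60))}\le\bar b^{\,c/\log\gamma}.$$
Use this once with $x=y$, $d=R$ and $d/\gamma=L_0/400$, starting from \eqref{seed}. Then use it a bounded number of times with $d=\alpha'R$ and $\gamma=100$. This proves \eqref{finalsmall}, in fact with exponent $c(\alpha')/\log M$. Finally, \eqref{gauss} follows from \eqref{finalsmall}, \eqref{onestep} with $\gamma=100$, and a covering argument.
\end{proof}

The following inequality is a standard commutator computation. We include it because we need weights that are not given by a formula.

\begin{lemma}\label{lem:carl}
Let $s=r_0-|x-y|$. Let $\Phi(s,t)$ and $\mu(s,t)$ be smooth on an open set $\mathcal O$ on which $x\ne y$. Suppose that on $\mathcal O$ we have $\Phi_s>0$, $\Phi_{ss}\ge0$, $\mu\ge4\Phi_s/|x-y|$ and
\begin{equation}\label{convex}
\Phi_{tt}+4\Phi_s\Phi_{st}+4\Phi_s^2\Phi_{ss}-2\mu\Phi_t-\mu^2-\Delta\mu-\Delta^2\Phi\ge3\mu\Phi_s^2 .
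\end{equation}
Then for $w$ compactly supported in $\mathcal O$, with $\partial_tw$ and $\nabla^2w$ continuous,
\begin{equation}\label{carl}
\iint e^{2\Phi}\mu\big(|\nabla w|^2+\Phi_s^2|w|^2\big)\le3\iint e^{2\Phi}|(\partial_t-\Delta)w|^2 .
\end{equation}
\end{lemma}

\begin{proof}
By density we may take $w$ smooth and scalar. Let $f=e^\Phi w$ and $W=\Phi_s^2+\Phi_t$. Then $e^\Phi(\partial_t-\Delta)w=Sf+Af$, where
$$Sf=-\Delta f-Wf,\qquad Af=\partial_tf+2\nabla\Phi\cdot\nabla f+\Delta\Phi\,f .$$
Integration by parts gives
$$2\iint Sf\,Af=\iint4\nabla^2\Phi(\nabla f,\nabla f)+\big(\Phi_{tt}+4\Phi_s\Phi_{st}+4\Phi_s^2\Phi_{ss}-\Delta^2\Phi\big)f^2 .$$
Also,
$$\iint|Sf|^2\ge\iint\big(2\mu fSf-\mu^2f^2\big)=\iint2\mu|\nabla f|^2-(2\mu W+\mu^2+\Delta\mu)f^2 .$$
The eigenvalues of $\nabla^2\Phi$ are $\Phi_{ss}$ and $-\Phi_s/|x-y|$. Adding the two displays yields $\iint|Sf+Af|^2\ge\iint\mu(|\nabla f|^2+\Phi_s^2f^2)$, and \eqref{carl} follows.
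\end{proof}

We apply \eqref{carl} to $w=\chi\omega$, where $\chi$ is a cut-off. The terms $v\cdot\nabla w$ and $w\cdot\nabla v$ from the vorticity equation are absorbed by the left side provided that
\begin{equation}\label{absorb}
|v|^2+\Phi_s^{-2}|\nabla v|^2\le\mu/100\qquad\text{on }\mathcal O .
\end{equation}
All remaining terms are supported where $\chi$ is not locally constant.

Our first application gives decay that is linear in the depth $\kappa L$, rather than quadratic as in \eqref{gauss}. The weight is modeled on the half-space weight in \cite{ESS}.

\begin{proposition}\label{pro:hopf}
There is a universal $\delta\in(0,1)$ such that the following holds for each fixed $\kappa\in(0,\frac1{10})$ and $M\ge M_0(\kappa)$. Let $N\le k<n$, $\tau=\tau_{k+1}$ and $L_0/2\le L\le\frac12$. Suppose that $B(y,L)\times[-\tau_k,0]$ is clear. Then, with $\lambda=\delta L/\tau$,
\begin{equation}\label{hopf}
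\int_{-2\tau}^{-\tau/2}\int_{B(y,(1-\kappa/4)L)}\big(|\omega|^2+|\nabla\omega|^2\big)\le e^{-5\kappa\lambda L}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\alpha$ be a small multiple of $\kappa$. By \eqref{mean} and \eqref{energy}, Lemma \ref{lem:gauss} applies with $R=(1-\alpha/2)L$, $\alpha'=\alpha/4$ and $T_1=\tau_k$. Put $s=L-|x-y|$. For $\alpha L\le s\le\frac34L$ and $-3\tau\le t\le0$, define
$$\Phi=\lambda L\Big(\alpha+\frac{t+3\tau}\tau\Big)\big(e^{16s/L}-1\big),\qquad\mu=\Phi_{ss}=16\Phi_s/L .$$
Then $\Phi_{tt}=0$ and $4\Phi_s\Phi_{st}\ge2\mu\Phi_t$. The terms $\mu^2$, $\Delta\mu$ and $\Delta^2\Phi$ are $O(\mu\Phi_s/L+\mu/L^2)$. Since $L\Phi_s\ge\alpha\lambda L$ is large, \eqref{convex} holds. Condition \eqref{absorb} holds because $\mu\ge\alpha\delta/\tau$.

Take a product cut-off $\chi$ with the following four transition regions.
\begin{itemize}
\item In $\alpha L\le s\le2\alpha L$ and in $0\le t+3\tau\le\alpha\tau$, we have $\Phi\lesssim\alpha\lambda L$.
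\item In $\frac12L\le s\le\frac34L$, we apply \eqref{gauss} with $d=L/8$ and dyadic $\bar s\in[\alpha^2\tau,3\tau]$.
\item In $-2\alpha^2\tau\le t\le-\alpha^2\tau$, we apply \eqref{gauss} with $d=\alpha L/4$ and $\bar s=\alpha^2\tau$.
\end{itemize}
In the last two regions, the integral of $|\omega|^2+|\nabla\omega|^2$ is at most $e^{-cL^2/\tau}$, with $c$ independent of $\alpha$. Everywhere we have $\Phi\le4e^{12}\delta L^2/\tau$. So for a small universal $\delta$, the right side of \eqref{carl} contributes at most $\tau^{-C}e^{C\alpha\lambda L}$.

On the set where $\frac14\kappa L\le s\le\frac12L$ and $-2\tau\le t\le-\tau/2$, we have $\chi=1$ and $\Phi\ge4\kappa\lambda L$. Taking $\alpha/\kappa$ small bounds this part of the integral in \eqref{hopf} by $e^{-6\kappa\lambda L}$. The part with $s\ge\frac12L$ is covered by \eqref{gauss}.
\end{proof}

\section{Proof of Theorem \ref{thm:local}}
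We use further universal constants, which are chosen in the order
$$K_1\gg1,\quad\gamma_*\ll1,\quad\kappa\ll1,\quad K_0\gg1,\quad e_2\ll1,\quad e_1\ll1,\quad a\gg1 .$$

\subsection{The radius of small vorticity}
Let $G$ be the set of times $t\in[-2\tau_N,-\tau_n]$ that are $(C_3M^2/|t|,|t|)$-good. For a large universal $C_3$, the maximal inequality shows that $G$ meets $[-2\tau_N,-\tau_N]$. For $t\in G$ and $N\le k\le n$, define
$$r(t)=\sup\{r\le\tfrac12:|\omega(\cdot,t)|\le\eta\text{ on }B(y,r)\},\qquad R_k=\sup_{t\in G,\ t\le-\tau_k}r(t).$$
The sequence $R_k$ is non-decreasing.

Apply \eqref{gauss} with $R=2L_0$, $d=L_0/4$, $T_1=\tau_{N-1}$ and $\bar s=\tau_N$. Interpolating with \eqref{seed} gives $R_N\ge L_0$.

For $t\in G$ and $E=C_3M^2/|t|$, we have $\beta_E(|t|)\le2^{-N/2}$. Proposition \ref{pro:persist} therefore shows that
\begin{equation}\label{baseline}
B(y,R_k-2^{-N/2})\times[-\tau_k,0]\ \text{ is clear.}
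\end{equation}

It suffices to prove that $R_n>\frac14$. Indeed, in that case $B(y,0.24)\times[-\tau_n,0]$ is clear. We then apply \eqref{mean} and \eqref{finalsmall} with $R=\frac15$ and $\alpha'=\frac1{16}$. Since $B(\frac18)\subset B(y,\frac3{16})$, all the conclusions of the theorem follow. From now on, suppose for contradiction that $R_n\le\frac14$.

\subsection{Choice of a time scale}
We claim that there is $k\in[N,n)$ such that, with $\tau=\tau_{k+1}$,
\begin{equation}\label{scale}
\int_{-2\tau}^{-\tau/2}g\,dt\le\frac{e_1L_0}{\sqrt n},\qquad R_{k+1}\le\Big(1+\frac{e_1}k\Big)R_k .
\end{equation}
The intervals of integration are disjoint, so the first condition fails for at most $M^7\sqrt n/e_1\le N$ indices. If the second failed for all other indices, then
$$5\log M\ge\log\frac{R_n}{R_N}\ge\frac{e_1}2\log\frac n{2N}.$$
This is false once $a$ is large in terms of $e_1$.

Fix such a $k$, and put
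$$L=R_k-2^{-N/2},\qquad\lambda=\frac{\delta L}\tau,\qquad E=\frac{e_2\lambda}{\sqrt n},\qquad\beta=\beta_E .$$
By \eqref{baseline}, the estimate \eqref{hopf} holds.

Let $I=[-\frac32\tau,-\tau]$, and let $G'$ be the set of $(E,\tau/2)$-good times in $I$. Then $G'\subset G$. By \eqref{scale} and the maximal inequality, $|I\setminus G'|\le\tau/100$ when $e_1$ is small. For $t\in I$, define
$$\tilde r(t)=\max\Big(L,\ \sup_{t'\in G',\ t'\le t}\big(r(t')-\beta(t-t')\big)\Big).$$
This function has four properties.
\begin{enumerate}
\item[(i)] The set $B(y,\tilde r(t))\times\{t\}$ is clear, by \eqref{baseline} and Proposition \ref{pro:persist}.
\item[(ii)] For $t'\le t$ we have $\tilde r(t)\ge\tilde r(t')-\beta(t-t')$, because $\beta$ is subadditive.
\item[(iii)] We have $L\le\tilde r\le R_{k+1}\le(1+3e_1/k)L$.
\item[(iv)] On $G'$ we have $\tilde r\ge r$.
\end{enumerate}
We will find $t_0\in G'$ at which (iv) fails.

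\subsection{Choice of a time}
Let $\ell_j=2^jK_0n/\lambda$ and $\theta_j=\ell_j/\lambda$ for $0\le j\le J$, where $J$ is determined by $\tau/8\le\theta_J<\tau/4$. Note that $J\lesssim k$. For $t_0\in I_0:=[-\frac54\tau,-\frac98\tau]$, put
$$b_j=\tilde r(t_0)-\tilde r(t_0-\theta_j)+2\beta(\theta_j).$$
By (ii),
\begin{equation}\label{cone}
b_j\ge\beta(\theta_j),\qquad\tilde r(t)\ge\tilde r(t_0)-b_j\quad\text{for }t\in I,\ |t-t_0|\le\theta_j .
\end{equation}
By (iii), the integral of $\tilde r(t_0)-\tilde r(t_0-\theta_j)$ over $t_0\in I_0$ is at most $3e_1L\theta_j/k$. So the mean of $\sum_jb_j/\ell_j$ over $I_0$ is at most a constant times
$$\frac{Je_1L}{k\lambda\tau}+\frac{\beta(\theta_0)}{\ell_0}\lesssim\frac{e_1}\delta+K'\Big(\frac E\lambda\Big)^{9/10}+\frac{K'}{\sqrt{K_0}} .$$
We can therefore fix $t_0\in I_0\cap G'$ with
\begin{equation}\label{dini}
\sum_jb_j/\ell_j\le\gamma_*/4 .
\end{equation}
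From now on we write $r_0=\tilde r(t_0)$ and $s=r_0-|x-y|$.

\subsection{The velocity near the boundary of the ball}
Let
$$a_j=\sup_{\ell_j\le s\le2\ell_j}\big(\|\zeta_s*v(t_0)\|_{L^\infty(B(1))}+s\|\nabla\zeta_s*v(t_0)\|_{L^\infty(B(1))}\big),$$
$$q_j=1+a_j^2+E^2(E\ell_j)^{-36/19}.$$
Extend $v(\cdot,t_0)$ from $B(2)$ to $H^1(\R^3)$. Its Littlewood-Paley pieces have $L^\infty$ norms $\lesssim2^{i/2}c_i$, where $\sum c_i^2\lesssim E$. Hence
$$\ell_j^{1/2}a_j\lesssim\sum_i\min\big((2^i\ell_j)^{1/2},(2^i\ell_j)^{-1/2}\big)c_i .$$
Since $E\ell_0=e_2K_0\sqrt n\ge1$, Young's inequality gives
\begin{equation}\label{hardy}
\sum_j\ell_jq_j\lesssim E .
\end{equation}

Now suppose that $\ell_j\le s\le2\ell_j$, that $B(x,s/2)\times\{t\}$ is clear, and that $t\in I$ satisfies $\beta(|t-t_0|)\le s$. By \eqref{NSE} and \eqref{L6},
$$|\partial_t\zeta_s*v|+s|\partial_t\nabla\zeta_s*v|\lesssim s^{-2}(g+s^{-1}).$$
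We have $s^{-1}\le E$, and $t_0$ is good. So the integral of this quantity between $t_0$ and $t$ is
$$\lesssim E|t-t_0|s^{-2}\le E(Es)^{-18/19}.$$
Together with \eqref{mean}, this gives
\begin{equation}\label{drift}
|v(x,t)|^2+s^2|\nabla v(x,t)|^2\lesssim q_j .
\end{equation}

\subsection{The weight}
Define
$$\gamma_j=\frac{b_j}{\ell_j}+\frac{\ell_jq_j}\lambda+\frac8\delta\min\Big(\frac{\ell_j}L,\kappa\Big)+1_{j=0}\,\frac{\ell_0E^2}\lambda .$$
Note that $\ell_0E^2/\lambda=K_0e_2^2$. By \eqref{dini}, \eqref{hardy} and the choice of $\kappa$ and $e_2$, we have $\sum_j\gamma_j\le\gamma_*$. For $\sigma>0$, let
$$\Gamma(\sigma)=\sum_j\gamma_j\frac{(\sigma/\ell_j)^{1/2}}{1+\sigma/\ell_j}.$$
Then $\sigma\Gamma(\sigma)$ is increasing and $\Gamma(\sigma)/\sigma$ is decreasing. Moreover,
\begin{equation}\label{Gamma}
\begin{gathered}
\Gamma\le\gamma_*,\qquad\int_0^\infty\Gamma\,\frac{d\sigma}\sigma\lesssim\gamma_*,\qquad|\sigma^i\Gamma^{(i)}|\lesssim_i\Gamma,\\
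\sigma\Gamma(\sigma)\ge\ell_j\gamma_j/5\quad\text{for }\sigma\ge\ell_j/2 .
\end{gathered}
\end{equation}
Put
$$\langle s\rangle=(s^2+\ell_0^2)^{1/2},\qquad\sigma=\big(\langle s\rangle^2+\lambda^2(t-t_0)^2\big)^{1/2},\qquad s_*=4\ell_0 .$$
For $-s_*\le s\le\kappa L$, define
$$\mu(s)=K_1\lambda\frac{\Gamma(\langle s\rangle)}{\langle s\rangle},\qquad\Psi=40\lambda\,\sigma\Gamma(\sigma),\qquad\Phi=\phi(s)-\Psi,$$
where $\phi''=\mu$, $\phi(-s_*)=0$ and $\phi'(-s_*)=\lambda$.

We check the hypotheses of Lemma \ref{lem:carl}. Since $\sigma\ge\langle s\rangle$, for large $K_1$ we have
$$|\Psi_{ss}|+\lambda^{-1}|\Psi_{st}|+\lambda^{-2}|\Psi_{tt}|\le C\lambda\Gamma(\sigma)/\sigma\le\mu/100 .$$
For small $\gamma_*$, \eqref{Gamma} gives
$$\lambda\le\phi'\le2\lambda,\qquad|\Psi_s|+\lambda^{-1}|\Psi_t|\le\lambda/100,\qquad\Psi\le\lambda\sigma/2 .$$
Whenever $\ell_j\le\langle s\rangle\le5\ell_j$,
\begin{equation}\label{mulower}
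\mu(s)\gtrsim K_1\lambda\gamma_j/\ell_j .
\end{equation}
The third term in $\gamma_j$ thus gives $\mu\gtrsim K_1\lambda/L$, so that $\mu\ge4\Phi_s/|x-y|$. Finally,
$$\mu^2+|\Delta\mu|+|\Delta^2\Phi|\lesssim\mu\big(\lambda/\ell_0+\ell_0^{-2}\big)\lesssim\mu\lambda^2/n .$$
These bounds imply $\Phi_s>0$, $\Phi_{ss}\ge0$ and \eqref{convex}.

Let $\mathcal O=\{\Phi>0,\ -s_*<s<\kappa L\}$. On $\mathcal O$ we have
\begin{equation}\label{support}
20\,\sigma\Gamma(\sigma)<s+s_* .
\end{equation}
Since $\ell_J\gamma_J\ge\kappa L$ and $4s_*\le\kappa L$, it follows from \eqref{Gamma} that $|t-t_0|<\tau/8$ on $\mathcal O$. Given $(x,t)\in\mathcal O$, let $i$ be the least index with $|t-t_0|\le\theta_i$. Then $\sigma\ge\ell_i/2$. So \eqref{cone}, \eqref{Gamma} and \eqref{support} give
\begin{equation}\label{bsmall}
\beta(|t-t_0|)\le b_i\le(s+s_*)/4 .
\end{equation}
We now verify regularity and \eqref{absorb} at $(x,t)$.

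\textbf{Case (a): $s\ge s_*$.}
Here $b_i\le s/2$. By (i) and \eqref{cone}, the set $B(x,s/2)\times\{t\}$ is clear. So \eqref{drift} applies for the index $j$ with $\ell_j\le s<2\ell_j$. By \eqref{mulower}, $\mu\gtrsim K_1q_j$. Since $s\Phi_s\ge1$, condition \eqref{absorb} follows for large $K_1$.

\textbf{Case (b): $|s|<s_*$.}
By \eqref{bsmall}, $\sqrt{n|t-t_0|}\le s_*$. Thus
$$|t-t_0|\le16K_0^2e_2^2E^{-2}\le c_0E^{-2}.$$
Lemma \ref{lem:epoch} gives $|v|\lesssim E$ and $|\nabla v|\lesssim E^2\le E\lambda$. By \eqref{mulower} with $j=0$, we have $\mu\gtrsim K_1E^2$. Again \eqref{absorb} follows.

In both cases $|\omega|+|\nabla\omega|\le2^{Cn}$.

\subsection{Conclusion}
Apply Lemma \ref{lem:carl} to $\chi_1(\Phi)\chi_2(s)\omega$. Here $\chi_1$ rises from $0$ to $1$ on $[1,2]$, and $\chi_2$ falls from $1$ to $0$ inside $(\kappa L/2,\kappa L)$.

Where $\Phi\le2$, the cut-off errors contribute at most $2^{Cn}$. Where $s\ge\kappa L/2$, property (iii) gives $|x-y|\le(1-\kappa/4)L$, and also $2\Phi\le5\kappa\lambda L$. By \eqref{hopf}, the errors there contribute at most $2^{Cn}$ as well. Hence
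$$\iint_{\{\Phi\ge2,\ s\le\kappa L/2\}}e^{2\Phi}|\omega|^2\le2^{Cn},$$
with $C$ independent of $K_0$.

If $|t-t_0|\le\lambda^{-2}$ and $s\ge-2/\lambda$, then
$$\Phi\ge\lambda(s+s_*)-\lambda\sigma/2\ge2\lambda\ell_0=2K_0n .$$
Using \eqref{hopf} once more for $s\ge\kappa L/2$, we obtain
$$\int_{|t-t_0|\le\lambda^{-2}}\int_{B(y,r_0+2/\lambda)}|\omega|^2\le2^{Cn}e^{-4K_0n}.$$
By Lemma \ref{lem:epoch}, $\omega$ is Lipschitz in space and time on this set, with constant $2^{Cn}$. For $K_0$ large in terms of $K$, it follows that $|\omega(\cdot,t_0)|\le\eta$ on $B(y,r_0+1/\lambda)$. Since $r_0\le\frac14$, this means that $r(t_0)>\tilde r(t_0)$, contradicting (iv). Therefore $R_n>\frac14$, and Theorem \ref{thm:local} is proved. \qed

\section{Proof of Theorems \ref{thm:torus}--\ref{thm:right}}
\subsection{Proof of Theorem \ref{thm:torus}}
Write $\|\cdot\|$ for the norm of $L^2(\T^3)$, and put $\Lambda=\|\nabla v\|^2/\|v\|^2$. On an interval on which $v$ is a non-zero strong solution, the computation of \cite{BT} gives
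\begin{equation}\label{logconvex}
\frac d{dt}\log\|v\|=-\Lambda,\qquad\Lambda'\le\tfrac12\|v\|_{L^\infty}^2\Lambda .
\end{equation}
Let $t_*=M^{-5}$. Local theory gives $\int_0^{t_*}\|v\|_{L^\infty}^2dt\le1$. So $\Lambda\le2M^4$ on $[0,t_*]$, and \eqref{toruslower} holds there.

There is a universal $e_3>0$ with the following property. If $v$ is smooth near a time $t$ and $\|\nabla v(t)\|\le e_3$, then $v$ remains smooth and $\int_t^\infty\|v\|_{L^\infty}^2\le1$. Let $t_1<\infty$ be the infimum of such times $t$. If $t_1<t_*$, then \eqref{toruslower} follows at once from \eqref{logconvex}. We may thus assume that $t_1\ge t_*$.

For $T\ge t_*$ and any $x_0$, Theorem \ref{thm:local} applies to $32v(x_0+32x,T+1024t)$, with $M^6$ in place of $M$. The rescaled ball $B(\frac18)$ covers the torus. Put
$$\tau_*=e^{-M^{6C_0}},\qquad\varepsilon_*=\exp(-2/\tau_*).$$

Suppose that $\|v(T)\|\le\varepsilon_*$. Then $|\omega|+|\nabla\omega|\lesssim1$ on $\T^3\times[T-\tau_*,T]$. On this interval \eqref{logconvex} gives $\Lambda(t)\le2\Lambda(t')$ for $t'\le t$. Hence
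$$\|v(T-\tau_*/2)\|^3\le\|v(T)\|\,\|v(T-\tau_*)\|^2\le M^2\varepsilon_* .$$
By interpolation, $\|\nabla v(T-\tau_*/2)\|\le e_3$. Thus $t_1\le T-\tau_*/2$.

It follows that $\|v(T)\|>\varepsilon_*$ for all $t_*\le T\le T':=t_1+\tau_*/4$. In particular, $\int_{t_1}^{T'}\Lambda\,dt\le\log(M/\varepsilon_*)$. After $t_1$ we again have $\Lambda(t)\le2\Lambda(t')$ for $t'\le t$. So
$$\Lambda(t)\le8\tau_*^{-1}\log(M/\varepsilon_*)\qquad\text{for }t\ge T',$$
and \eqref{toruslower} follows.

Finally, let $B$ be a ball of radius $M^{-1}$, let $t\ge t_*$, and suppose that $\|\omega(\cdot,t)\|_{H^{-1}(B)}\le\varepsilon\le\varepsilon_*$. Theorem \ref{thm:local} gives $\|v(t)\|\le\|\omega(t)\|\lesssim\varepsilon^{M^{-6}}$. Comparing with \eqref{toruslower} and increasing $C_1$ proves the last assertion. \qed

\subsection{Proof of Theorem \ref{thm:right}}
The rescaled solution $rv(rx,r^2t)$ satisfies \eqref{energy} with $M=M(r)$, and it is singular at the origin. So \eqref{small} fails for it. Since $\|\omega\|_{H^{-1}}\lesssim\|v\|_{L^2}$, we obtain \eqref{trace} with $C_2=C_0+1$.

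If $v(\cdot,0)\in L^q(B(\rho))$, then the left side of \eqref{trace} is $O(r^{2-6/q})$ for $q>3$ and $o(1)$ for $q=3$. Under the first hypothesis, the right side is at least $\exp(-\sqrt{\log(1/r)})$ along a sequence. Under the second, it is bounded below along a sequence. In either case $v(\cdot,0)\notin L^q(B(\rho))$ for the stated $q$. By weak continuity in time and lower semicontinuity of the norm, $\|v(\cdot,t)\|_{L^q(B(\rho))}\to\infty$ as $t\downarrow0$. \qed

\end{document}
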